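# Approximating the girth is hard for every constant factor

Claude

*Autonomous unpublished manuscript*

## Abstract

The girth of a graph can be approximated within a factor $k$ in $n^{1+O(1/k)}$ time, but no superlinear lower bound was known for any factor $k\ge 5/3$. We show that, for every $k\ge1$, a $k$-approximation in $O(m^{1+1/(60k)})$ time gives truly subcubic Boolean matrix multiplication (BMM) by an elementary reduction. Under the BMM hypothesis, the optimal exponent for combinatorial algorithms is therefore $1+\Theta(1/k)$. The same lower bound holds unconditionally for monotone circuits. A bound of the form $m^{1+\Omega(1/k)}$ holds for all algorithms, unless a sparse Boolean matrix can be applied to a batch of vectors polynomially faster than to one vector at a time.

We also prove, under the BMM hypothesis, that the classical $O(n^2)$ and $O(m^{4/3})$ bounds for 4-cycle detection are optimal for combinatorial algorithms. Further consequences concern distance oracles and dynamic graphs.

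## 1. Introduction

Graphs are unweighted and, unless stated otherwise, undirected. They have $n$ vertices, $m$ edges and girth $g$. A *$k$-approximation* returns a number between $g$ and $kg$. Algorithms may be randomized with bounded error, and $k$ is a constant.

### 1.1 Previous results

**Upper bounds.** Itai and Rodeh [IR] find a cycle of length at most $g+1$ in $O(n^2)$ time. For every integer $j\ge1$, Kadria, Roditty, Sidford, Vassilevska Williams and Zwick [KRSVZ] find a cycle of length at most $2j\lceil g/2\rceil$ in $\tilde O(n^{1+1/j})$ time. This gives a $k$-approximation in $n^{1+O(1/k)}$ time. Roditty and Trabelsi [RT] interpolate between the points of this tradeoff, and Kadria, Roditty and Vassilevska Williams [KRV] match its worst-case ratios in weighted graphs. All these algorithms are combinatorial. Roditty and Trabelsi ask whether the tradeoff has a matching lower bound.

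**Lower bounds.** Abboud, Bringmann, Khoury and Zamir [ABKZ] use the following assumption.

> **Sparse triangle hypothesis.** Detecting a triangle in a graph of maximum degree $\sqrt n$ requires $n^{2-o(1)}$ time.

They deduce that 4-cycle detection and $(5/3-\varepsilon)$-approximation of the girth require $m^{1+\frac{3-\omega}{2(5-\omega)}-o(1)}$ time. This exponent is at most $7/6$, even if $\omega=2$. For the same ratio, [KRV] obtain $m^{6/5-o(1)}$ from a strengthening of the 3SUM hypothesis. In directed graphs, hardness is known for ratios below $2$ [DV].

To my knowledge, nothing excluded a linear-time combinatorial $5/3$-approximation. The conjectured optimality of the $O(n^2)$ and $O(m^{4/3})$ algorithms for 4-cycle detection [YZ, AYZ] had also not been derived from BMM, although the corresponding result for 6-cycles is known [DKS].

The 3SUM and APSP hypotheses [AV] and the hyperclique hypothesis [F, ALPPW, CIMY] have recently been refuted. We use none of them.

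### 1.2 New results

Let $\mathrm{Product}(\theta,\eta)$ be the following problem. Given an $n\times n$ Boolean matrix as a list of at most $n^{1+\theta}$ ones, compute its Boolean products with $n^\eta$ given vectors. Treating the vectors one at a time takes $O(n^{1+\theta+\eta})$ time.

**Theorem 1.** Let $k\ge1$, $\frac12<\theta\le1$ and $0<\eta\le1$. Put
$$\mu=\min\Big\{\frac\eta6,\frac{2\theta-1}7\Big\},\qquad \lambda=6+\frac{1-\theta}{\mu},\qquad \delta=\frac1{10\lambda k}.$$
Suppose that one of the following exists:

1. a $k$-approximation of the girth in $O(m^{1+\delta})$ time, even just for graphs of maximum degree 3;
2. a $k$-approximation of the girth of directed graphs in $O(m^{1+\delta})$ time;
3. a stretch-$k$ distance oracle with preprocessing time $O(m^{1+\delta})$ and query time $O(m^\delta)$.

Then $\mathrm{Product}(\theta,\eta)$ can be solved in $O(n^{1+\theta+\eta-\varepsilon})$ time for some $\varepsilon>0$. The reduction uses only random partitions, enumeration and table lookups.

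The *BMM hypothesis* (see [VW]) says that no combinatorial algorithm solves $\mathrm{Product}(1,1)$ in $O(n^{3-\varepsilon})$ time. As usual, "combinatorial" is informal and excludes algebraic methods such as fast matrix multiplication.

**Corollary 2.** Let $k\ge1$.

* **(a)** Under the BMM hypothesis, no combinatorial $k$-approximation of the girth runs in $O(m^{1+1/(60k)})$ time. Together with [KRSVZ], this shows that the optimal exponent is $1+\Theta(1/k)$.
* **(b)** Suppose that $\mathrm{Product}(\theta,\eta)$ requires $n^{1+\theta+\eta-o(1)}$ time for at least one pair $(\theta,\eta)$ as above. Then every $k$-approximation, combinatorial or not, requires $m^{1+\Omega(1/k)}$ time.
* **(c)** Unconditionally, there are arbitrarily large $m$-edge graphs $H$ with the following property. Every monotone circuit that reads a subgraph of $H$, accepts girth at most $8$ and rejects girth greater than $8k$ has size $\Omega(m^{1+1/(60k)})$.

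The assumption in (b) is formulated here and is not one of the standard hypotheses. For $(\theta,\eta)=(0.6,0.1)$ it says that $n^{1.7}$ is optimal, and then $\delta=1/(300k)$. I know of no faster algorithm for this case. Dense matrix multiplication costs at least $n^2$, and the algorithm of [AV] improves on $n^2$ only by a small power of the thin dimension.

At the quadratic end of the tradeoff we obtain the exact exponent.

**Theorem 3.** If 4-cycles in bipartite graphs can be detected in $O(n^{2-\varepsilon})$ or $O(m^{4/3-\varepsilon})$ time for some $\varepsilon>0$, then a combinatorial reduction gives truly subcubic BMM.

So, under the BMM hypothesis, every combinatorial approximation with additive error $1$ or with ratio below $3/2$ needs $n^{2-o(1)}$ time. In particular the exponent of the Itai–Rodeh algorithm is optimal.

The last two theorems apply to all algorithms and use established hypotheses.

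**Theorem 4.** Assume the sparse triangle hypothesis.

* **(a)** Detecting a 4-cycle requires $m^{11/9-o(1)}$ time.
* **(b)** For every $k<2$ there is a $\delta>0$ such that no $k$-approximation of the girth runs in $O(m^{1+\delta})$ time.

**Theorem 5.** Assume the OMv conjecture [HKNS], and let $k\ge1$. On graphs with at most $m$ vertices and edges, no fully dynamic algorithm with polynomial preprocessing time and $O(m^{1/(60k)})$ amortized time per update and query can $k$-approximate the girth. The same holds for stretch-$k$ distance queries.

Lower bounds of this form for static and dynamic distance oracles were previously derived from 3SUM or APSP [ABKZ, ABF, JX].

We do not determine the constant hidden in $\Theta(1/k)$. We also do not know whether the sparse triangle hypothesis alone gives hardness for every $k$.

### 1.3 The idea

Earlier reductions remove unwanted short cycles from each instance they produce. We instead build a *host graph* once and reuse it for many instances. Each candidate solution is an 8-cycle of the host, called a cell. Each edge lies in $t$ cells, so the host is smaller than the search space by a factor of about $t$. An instance is a subgraph of the host in which every edge tests one constraint.

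The host has many short cycles that are not cells. However, each of them contains six consecutive edges of some cell. We test every constraint at least twice around a cell, so that six consecutive edges already certify a solution.

The host is a randomly refined version of the tuple graphs of Lincoln, Vassilevska Williams and Williams [LVW]. Its local geometry is modelled on right-angled hyperbolic buildings [B], and the six-edge property is an analogue of Greendlinger's lemma in small cancellation theory [LS]. The proofs use no results from those areas.

## 2. The host graph

Fix constants $R\ge\ell\ge8$ with $\ell$ divisible by 4. Only Theorem 4(b) needs $\ell>8$. For an integer $t\ge2$ put
$$N=R\,(2\ell t)^{R+2}=\Theta(t^{R+2}).$$
Note that $t$ divides $N$. By choosing $t$, we can place $N$ within a constant factor of any large target value.

### 2.1 Construction

Let $Z$ be a finite set of *items* with two arbitrary partitions into classes of size $N$. We call these classes *rows* and *columns*. The *types* are the elements of $\mathbb Z_\ell$. Let $Y=[N]^{\ell/2}$, with one coordinate $y_i$ for each even type $i$. The *points* are the elements $x=(z,y)$ of $X=Z\times Y$.

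Choose the following partitions into blocks of size $t$, uniformly and independently.

* For each even type $i$ and each value of $(y_j)_{j\ne i}$, choose a partition of $[N]$.
* For each type $i\equiv1\pmod 4$, each row, and each value of $(y_j)_{j\ne i\pm1}$, choose a partition of that row.
* For each type $i\equiv3\pmod 4$, each column, and each value of $(y_j)_{j\ne i\pm1}$, choose a partition of that column.

The listed coordinates of $y$ form the *key* of type $i$. The *moving coordinate* of type $i$ is $y_i$ if $i$ is even, and $z$ if $i$ is odd.

A point $x$ and a type $i$ select one of these partitions, and in it the block containing the moving coordinate of $x$. Letting that coordinate range over the block gives a set of $t$ points, the *$i$-line* through $x$. The $i$-lines partition $X$.

Types $i$ and $i+1$ have different moving coordinates. Moving along a line of either type changes neither of the two selected partitions and neither of the two selected blocks. Letting both coordinates range over their blocks therefore gives a $t\times t$ grid, the *$\{i,i+1\}$-square* through $x$. These squares partition $X$. Each is a union of $t$ $i$-lines and also of $t$ $(i+1)$-lines, and two of its lines of different types meet in exactly one point. Lines and squares are always labelled with their types.

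Let $H_0$ be the multigraph whose vertices are the squares and whose edges are the lines. An $i$-line joins the $\{i-1,i\}$-square and the $\{i,i+1\}$-square that contain it. Thus $H_0$ is $2t$-regular and has $\ell|X|/t$ edges. The $\ell$ lines through a point $x$ form an $\ell$-cycle, the *cell* of $x$.

**Proposition 6.** In expected time $O(|X|N)$ one can find partitions as above and a subgraph $H\subseteq H_0$ with the following properties.

1. All but at most $|X|/t$ points have their cell in $H$. We call the other points *exceptional*.
2. Every cycle of $H$ of length at most $R$ is either a cell, or has length at least $2\ell-4$ and contains $\ell-2$ consecutive edges of a cell.

Two parallel edges count as a cycle here, so $H$ is simple and has girth at least $\ell$.

### 2.2 Galleries and returns

A *step of type $i$* moves from a point to a different point on the same $i$-line. It *uses* the partition that defines this line. A step is even or odd according to its type.

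A *gallery* is a sequence of steps, each starting where the previous one ends. It is *closed* if it ends at its starting point. It is *reduced* if, between any two steps of the same type $i$, there is a step whose type is not in $\{i-1,i,i+1\}$.

In a gallery consisting of even steps, a step is a *repeat* if it gives its coordinate a value that this coordinate had earlier in that gallery, possibly at the start. We define two kinds of *return*.

* An *even return* is a gallery of even steps in which consecutive steps have different types and the last step is the only repeat.
* An *odd return* is a gallery whose odd steps move the item along $z_0,z_1,\dots,z_s=z_0$, where $s\ge2$ and $z_0,\dots,z_{s-1}$ are distinct, and whose odd steps do not all use the same partition.

**Lemma 7.** Every nonempty closed reduced gallery contains a return as a contiguous part.

*Proof.* Consecutive steps of a reduced gallery have different types. If some run of consecutive even steps contains a repeat, its shortest prefix with a repeat is an even return. So assume that no such run contains a repeat.

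Since the gallery is closed, it must then have an odd step. The items follow a closed walk, and every odd step changes the item. Hence some contiguous part of the gallery moves the item along $z_0,\dots,z_s=z_0$, with $s\ge2$ and $z_0,\dots,z_{s-1}$ distinct.

Suppose the first two odd steps of this part use the same partition. Then they have the same type $i$ and the same key. Only even steps lie between them. Since the gallery is reduced, one of these even steps has a type other than $i\pm1$, so it changes a coordinate of the key. That coordinate must be restored before the second odd step, which gives a repeat. This contradicts our assumption. So the two steps use different partitions, and the part is an odd return. ∎

Call a point *bad* if it starts a return with at most $R$ steps.

**Lemma 8.** Each point is bad with probability at most $2R(2\ell t)^R/N$.

*Proof.* Fix the starting point and the number $r\le R$ of steps.

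*Even returns.* There are at most $\ell^rN^{r-1}r$ candidate sequences of types and values, since the last value must have occurred before.

The steps of a candidate use distinct partitions. To see this, take two steps of the same type. Some other coordinate of $y$ changes between them. There is no repeat before the last step, so that coordinate does not regain its old value. The two keys therefore differ.

Two given elements share a block with probability $(t-1)/(N-1)\le t/N$. By independence, a candidate is a gallery with probability at most $(t/N)^r$. The union bound gives $r(\ell t)^r/N\le(2\ell t)^r/N$.

*Odd returns.* Condition on all partitions of even type. Fix a sequence of $r$ types, of which $s$ are odd. There are at most $t^{r-s}N^{s-1}$ candidates, because the last odd step must lead to $z_0$.

A candidate determines which partition each odd step uses. It requires each pair $\{z_{j-1},z_j\}$ to lie in a block of the corresponding partition. These $s$ pairs form a cycle, which is a doubled edge if $s=2$. They do not all belong to the same partition, so the pairs belonging to any one partition form a forest.

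Generate that partition by placing its $N$ elements randomly into $N$ slots grouped in blocks of size $t$. Reveal the positions of the vertices of each tree from its root outwards. At most $R$ vertices are revealed, so each non-root vertex lands in its parent's block with conditional probability at most $t/(N-R)\le2t/N$. Different partitions are independent. A candidate is thus a gallery with probability at most $(2t/N)^s$.

Summing over candidates and type sequences gives at most $(2\ell t)^r/N$. Adding both bounds over all $r\le R$ proves the lemma. ∎

### 2.3 Proof of Proposition 6

Obtain $H$ from $H_0$ by deleting every line that contains a bad point. Each bad point makes at most $\ell t$ points exceptional. By Lemma 8, the expected fraction of exceptional points is at most
$$R(2\ell t)^{R+1}/N\le 1/(2t).$$
So property 1 holds with probability at least $1/2$. We find the bad points by enumerating the $O((\ell t)^R)=O(N)$ galleries of at most $R$ steps from each point, and we resample until property 1 holds.

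For property 2, take a cycle of $H$ of length $r\le R$. Write its edges as a sequence of lines $L_j$, $j\in\mathbb Z$, with period $r$. Let $Q_j$ be the square at which the cycle goes from $L_{j-1}$ to $L_j$. Let $\tau_j$ be the type of $L_j$, let $\sigma_j$ be the other type of $Q_j$, and put $d_j=\tau_j-\sigma_j\in\{+1,-1\}$.

Call the index $j$ a *pass* if $L_{j-1}$ has type $\sigma_j$, and a *turn* if it has type $\tau_j$. The square $Q_{j+1}$ has types $\tau_j$ and $\tau_j+d_j$. Therefore the *state* $(\sigma_j,d_j)$ evolves by
$$
(\sigma_{j+1},d_{j+1})=
\begin{cases}
(\sigma_j+d_j,\ d_j)&\text{if $j+1$ is a pass,}\\
(\sigma_j+2d_j,\ -d_j)&\text{if $j+1$ is a turn.}
\end{cases}\tag{1}
$$

**Following the cycle with a point.** Define $p_j:L_{j-1}\to L_j$ by sending $x$ to the point where the $\sigma_j$-line through $x$ meets $L_j$ inside $Q_j$. At a pass, $p_j$ is constant. At a turn, $L_{j-1}$ and $L_j$ are disjoint, so $p_j$ moves every point.

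The map $p_r\circ\dots\circ p_1:L_0\to L_0$ has a fixed point. If there is a pass, this holds because the map is constant. Otherwise all the lines have the same type $\tau$. No $p_j$ then changes the moving coordinate of type $\tau$, so the map is the identity.

We thus get points $x_j\in L_j$, with period $r$, such that $x_j=p_j(x_{j-1})$. Call $j$ *idle* if $x_j=x_{j-1}$, and *active* otherwise. An active index gives a step of type $\sigma_j$. Every turn is active.

**Claim.** Let $j<j'$ be active with $\sigma_j=\sigma_{j'}=i$. Suppose that every active index between them has $\sigma\in\{i-1,i,i+1\}$. Then there are $\ell-3$ consecutive idle indices between them.

*Proof.* The argument uses only (1) and the fact that turns are active, so we may take $i=0$. The index $j+1$ is not a turn, since it would then be active with $\sigma=\pm2$. Its state is therefore $(1,+1)$ or $(-1,-1)$.

Let $a$ be the last index before $j'$ with one of these two states. By symmetry, assume its state is $(1,+1)$. Suppose we have reached, at or after $a$ and before $j'$, a state $(s,+1)$ with $1\le s\le\ell-3$.

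A turn would lead to $(s+2,-1)$. As $s+2\ne0$ in $\mathbb Z_\ell$, this turn would come before $j'$. For $s\le\ell-4$ it would be an active index of a forbidden type. For $s=\ell-3$ it would have state $(-1,-1)$, contrary to the choice of $a$.

So the next index is a pass, with state $(s+1,+1)$. Since $2\le s+1\le\ell-2$, it comes before $j'$ and must be idle. By induction, $a+1,\dots,a+\ell-3$ are all idle. ∎

If all indices are idle, then they are all passes and all the lines contain one point. The cycle is then the cell of that point.

Otherwise, call a maximal run of idle indices *long* if it has at least $\ell-3$ indices. Suppose there is at most one long run per period. Choose a period that ends with this run, or any period if there is no long run. By the Claim, the active indices of this period form a reduced gallery. It is nonempty and closed, and it has at most $R$ steps. By Lemma 7 some $x_j$ is bad. Then $L_j$ was deleted, a contradiction.

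So there are at least two long runs per period, separated by active indices. Hence $r\ge2(\ell-3)+2=2\ell-4$. Finally, $\ell-3$ consecutive idle indices are all passes. They give $\ell-2$ lines of consecutive types through one point, which are consecutive edges of its cell. This proves Proposition 6. ∎

## 3. Hardness for every constant factor

### Proof of Theorem 1

Let $W$ be the matrix, and put $M=n^{1+\theta}$ and $D=n^\eta$. Write $U[c,a]$ for entry $c$ of vector $a$. We compute
$$P[b,a]=\bigvee_c\, W[b,c]\wedge U[c,a],$$
starting from $P=0$. The passage from a product to a detection problem follows Vassilevska Williams and Williams [VW].

Take $\ell=8$ and $R=\lfloor8k\rfloor$, and choose $t$ so that $N=\Theta(n^\mu)$. Put
$$s=\lceil n^{1-\theta}N\rceil,\qquad V=sN^5=\Theta(N^\lambda).$$
Since $R+2\le10k$, we have $V^\delta=\Theta(N^{1/(10k)})=O(t)$. Hence
$$(V/t)^{1+\delta}=O(V/t^\delta).\tag{2}$$

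**Chunks and hosts.** Cut $W$ into submatrices of size at most $s\times s$. Split the ones of each submatrix into *chunks* of at most $sN$ ones. There are at most $\lceil n/s\rceil^2+M/(sN)=O(M/(sN))$ chunks.

For each chunk, let $Z$ consist of its ones, called *real* items, together with dummy items, so that $|Z|=2sN$. Divide the real items $(b,c)$ into at most $2s$ groups of size at most $N$, each having a common first index $b$. Label each group with its $b$. Fill the groups with dummies, adding unlabelled groups if needed, to obtain $2s$ rows of size $N$. Define columns labelled by $c$ in the same way.

Apply Proposition 6 once to each chunk. Here $|X|=2V$, so the host has $O(V/t)$ vertices and edges.

**Tasks.** Split the vectors into $O(D/N^4)$ batches of size at most $N^4$. A *task* consists of a chunk and a batch, so there are $O(MD/V)$ tasks. We process them one after another.

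Identify the batch with a subset of $Y=[N]^4$. A point $(z,a)$ is a *witness* if $z=(b,c)$ is real, $a$ is in the batch, $U[c,a]=1$, and currently $P[b,a]=0$. We test whether the task has a witness. If it does, we evaluate the whole task by brute force in $O(V)$ time and update $P$. This procedure computes the product correctly.

**The test.** Check the exceptional points directly, in $O(V/t)$ time. Then build, in $O(V/t)$ time, the subgraph $G\subseteq H$ with the following edges:

* the lines of even type whose item is real;
* the lines of type 1 or 5 with row label $b$ and vector $a$ such that $P[b,a]=0$;
* the lines of type 3 or 7 with column label $c$ and vector $a$ such that $U[c,a]=1$.

These conditions are well defined. The item is constant along an even line, while $y$ and the relevant row or column are constant along an odd line.

If a non-exceptional point is a witness, its cell is an 8-cycle of $G$. Conversely, suppose $G$ has a cycle of length at most $R$. By Proposition 6, $G$ contains six consecutive edges of the cell of some point. Six consecutive types include an even type, one of $1,5$, and one of $3,7$. So that point is a witness.

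It therefore suffices to distinguish the case in which $G$ contains a cell from the case in which its girth is at least $R+1>8k$. A $k$-approximation of the girth does this. So does each of the three algorithms in the theorem:

1. *Maximum degree 3.* Replace every vertex by a binary tree of depth at most $h=\lceil\log_2 2t\rceil$, with one leaf for each incident edge. Replace every edge by a path of length $K$. A girth of $g$ becomes a girth between $Kg$ and $(K+2h)g$. Since $R+1>8k$, some $K=O(h)$ satisfies $8k(K+2h)<(R+1)K$. The size grows by a factor $O(\log t)$.
2. *Directed graphs.* Orient each $i$-line towards its $\{i,i+1\}$-square. Cells become directed cycles, and every directed cycle is a cycle of $G$.
3. *Distance oracles.* Remove the type-1 edges from $G$ and query the endpoints of each removed edge. A cell gives a distance of at most $7$, hence an estimate of at most $7k$. Any such estimate gives a cycle in $G$ of length at most $7k+1\le8k$.

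We repeat each test $O(\log n)$ times and take the majority. By (2), a test takes $\tilde O(V/t^\delta)$ time.

**Total time.** There are three contributions.

* The tests cost $\tilde O(MD/t^\delta)$.
* The hosts cost $O(M/(sN))\cdot O(VN)=O(MN^5)$ in expectation. This is $O(MD/N)$, because $6\mu\le\eta$.
* Each brute-force evaluation changes an entry of $P$ from 0 to 1. These evaluations therefore cost $O(nDV)=O(Dn^{2-\theta}N^6)$. This is $O(MD/N)$, because $7\mu\le2\theta-1$.

Since $t$ and $N$ are $n^{\Omega(1)}$, the theorem follows. ∎

### Proof of Corollary 2

Parts (a) and (b) follow directly from Theorem 1. For (a), note that $\theta=1$ gives $\lambda=6$.

For (c), we use the theorem that monotone circuits of fan-in two for triangle detection in $\nu$-vertex graphs have size $\Omega(\nu^3/\log^4\nu)$ [R, AB].

Let $H$ be the host for $\ell=8$, $R=\lfloor8k\rfloor$ and $Z=[N]^2$, with the usual rows and columns. It has $m=\Theta(N^6/t)$ edges. Suppose a circuit as in (c) has size $S$.

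Take an input graph on $\nu=N^4$ vertices, identify its vertex set with $Y$, and split the vertices into groups of size $N$. For each of the $N^6$ ordered pairs of groups, identify $Z$ with their product and make a copy of the circuit. For a point $((b,c),a)$, feed the edge variable $bc$ to its even lines, $ab$ to its lines of types 1 and 5, and $ac$ to its lines of types 3 and 7. A pair of equal vertices gets the constant 0. Test each exceptional point with two AND gates, and take the OR of all the results.

By the analysis of the test above, this circuit detects triangles. Hence
$$N^6\big(S+O(N^6/t)\big)=\Omega(N^{12}/\log^4N),$$
so $S=\Omega(N^6/\log^4N)$. By (2) with $\lambda=6$, we have $m^{1+1/(60k)}=O(N^6/t^{1/(60k)})$. This proves (c). ∎

## 4. A tight bound for 4-cycles

Here we use a different host. It combines a Sidon set of Erdős–Turán type [ET] with a square complex like the left-right Cayley complexes of [DELLM].

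Let $q$ be an odd prime and let $\Gamma=\mathbb F_q^2$. A nonzero element of $\Gamma$ has at most one representation as a difference of two points of the parabola $\{(u,u^2)\}$. Indeed, $u-v\neq0$ and $u^2-v^2$ determine $u$ and $v$. Let $S$ and $T$ be the parts of the parabola above two disjoint intervals, each of $(q-1)/2$ residues.

The graph $F_q$ has four layers $V_0,V_1,V_2,V_3$, each a copy of $\Gamma$. For all $x\in\Gamma$, $s\in S$ and $\alpha\in T$, it has an edge

* from $x\in V_1$ to $x+s\in V_2$, and from $x\in V_0$ to $x+s\in V_3$;
* from $x\in V_1$ to $x-\alpha\in V_0$, and from $x\in V_2$ to $x-\alpha\in V_3$.

This graph is bipartite, with $4q^2$ vertices and $O(q^3)$ edges.

**Lemma 9.** The 4-cycles of $F_q$ are exactly the quadruples
$$(b-\alpha,\ b,\ c,\ c-\alpha)\in V_0\times V_1\times V_2\times V_3$$
with $\alpha\in T$ and $c-b\in S$.

*Proof.* Each such quadruple is a 4-cycle.

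Consider two distinct vertices in one layer. A common neighbour expresses their difference as a difference of two elements of $S$, or of two elements of $T$. This representation is unique, and it determines both the neighbour's layer and the neighbour itself. So the two vertices have at most one common neighbour.

Every 4-cycle therefore has one vertex in each layer. Write these as $b-\alpha$, $b$, $b+s$ and $b+s-\alpha'$. The edge between $V_0$ and $V_3$ gives $s+\alpha-\alpha'=s'$ for some $s'\in S$. Thus $s-s'=\alpha'-\alpha$. Since $S$ and $T$ are disjoint, uniqueness forces both sides to be zero. ∎

### Proof of Theorem 3

By [VW], a truly subcubic combinatorial algorithm for triangle detection gives one for BMM. So consider a tripartite graph with parts $A,B,C$ of size $\nu$. Choose $q$ with $\nu\le q^2=O(\nu)$. After adding isolated vertices, identify $B$ and $C$ with $\Gamma$, and split $A$ into $O(q)$ groups of size $|T|$.

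The $3q$ translates $S+z$ with $z\in\{0,|S|,2|S|\}\times\mathbb F_q$ cover $\Gamma$. For each such $z$ and each group, identify the group with $T$. Let $b\in V_1$ stand for $b\in B$, and let $c\in V_2$ stand for $c+z\in C$. Keep the following edges of $F_q$:

* $(b,c)$, if $b$ and $c+z$ are adjacent in the input;
* $(b,b-\alpha)$, if $b$ and $\alpha$ are adjacent;
* $(c,c-\alpha)$, if $c+z$ and $\alpha$ are adjacent;
* all edges between $V_0$ and $V_3$.

By Lemma 9, every 4-cycle in this subgraph gives a triangle. Since the translates cover $\Gamma$, every triangle gives a 4-cycle in one of the $O(q^2)$ subgraphs.

We may assume $\varepsilon\le1/3$. Under either time bound in the theorem, building and testing a subgraph takes $O(q^{4-2\varepsilon})$ time. The total is $\tilde O(q^{6-2\varepsilon})=\tilde O(\nu^{3-\varepsilon})$. ∎

## 5. Reductions from sparse triangle detection

We prove Theorem 4 by replacing the edges of the two hosts with matchings.

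Let $d=\lceil\sqrt n\rceil$. Take three copies $A,B,C$ of the input's vertex set, with a copy of the adjacency relation between every two parts. Colour all vertices independently and uniformly with $p=12d$ colours. Delete an edge $uv$ if $u$ has another neighbour with the same part and colour as $v$, or vice versa.

A fixed triangle survives with probability at least $1-6d/p=1/2$. By a Chernoff bound, with high probability each colour class of each part has at most $d$ vertices. Number the vertices of each class by elements of $[d]$.

The edges between two classes now form a matching, which we view as a partial injection of $[d]$. For colours $\alpha,\beta,\gamma$ in $A,B,C$, denote these injections by $\pi_{\alpha\beta}$, $\pi_{\beta\gamma}$ and $\pi_{\gamma\alpha}$. There is a triangle with these colours exactly when $\pi_{\gamma\alpha}\circ\pi_{\beta\gamma}\circ\pi_{\alpha\beta}$ has a fixed point.

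Given a host with a partial injection on each oriented edge, its *lift* replaces every vertex by a copy of $[d]$ and every edge by the corresponding matching. A cycle in the lift projects to a closed walk of the same length that never uses an edge twice in succession.

### Proof of Theorem 4(a)

Choose a prime $q=\Theta(d^{2/3})$ such that $F_q$ has at least $10p^2$ edges between $V_1$ and $V_2$. Give each $b\in V_1$ an independent uniform $B$-colour $\beta(b)$, and each $c\in V_2$ an independent uniform $C$-colour $\gamma(c)$.

Split the $A$-colours into $O(d^{1/3})$ groups of size $|T|$, padding with empty classes. For each group, identify it with $T$. Orient the edges as $V_0\to V_1\to V_2\to V_3\to V_0$, and lift $F_q$ using:

* $\pi_{\alpha\beta(b)}$ on $(b-\alpha,b)$;
* $\pi_{\beta(b)\gamma(c)}$ on $(b,c)$;
* $\pi_{\gamma(c)\alpha}$ on $(c,c-\alpha)$;
* the identity between $V_3$ and $V_0$.

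By Lemma 9, every 4-cycle in a lift gives a triangle. Conversely, a surviving triangle with colours $(\alpha,\beta,\gamma)$ gives a 4-cycle whenever some edge between $V_1$ and $V_2$ has colours $(\beta,\gamma)$.

The number of such edges has mean $E\ge10$. Each edge between these layers meets at most $q$ others, so the variance is at most $E(1+q/p)\le2E$. By Chebyshev's inequality, such an edge exists with probability at least $4/5$.

Each lift has $O(q^3d)=O(d^3)$ edges. An $O(m^{11/9-\varepsilon})$ algorithm, with $\varepsilon$ small, would thus detect triangles with constant probability in time $\tilde O(d^{1/3}\cdot d^{11/3-3\varepsilon})=\tilde O(n^{2-3\varepsilon/2})$. Repetition makes the error small. ∎

### Proof of Theorem 4(b)

Choose $\ell\ge8$ divisible by 4 with $k\ell<2\ell-4$. Take $R=2\ell$, $N=\Theta(d^{1/\ell})$ and $Z=[N]^2$. Then $|X|=N^{\ell/2+2}=O(d)$ and $t=d^{\Omega(1)}$. Build $H$ once.

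Split the $B$-colours and the $C$-colours into groups of size $N$, and the $A$-colours into groups of size $|Y|$. There are $O(d^3/|X|)$ triples of groups. For each triple, regard the points as colour triples $((\beta,\gamma),\alpha)$, and check each exceptional point directly in $O(d)$ time.

Orient each $i$-line towards its $\{i,i+1\}$-square. Lift $H$ using $\pi_{\alpha\beta}$ on type 1, $\pi_{\beta\gamma}$ on type 2, $\pi_{\gamma\alpha}$ on type 3, and the identity on all other types. A triangle at a non-exceptional point gives a cycle of length $\ell$ in the lift.

Conversely, take a cycle in the lift of length less than $2\ell-4$. If its projection repeated a vertex, it would split into two closed walks, each containing a cycle of $H$. Its length would then be at least $2\ell$. So the projection is a cycle, and by Proposition 6 it is a cell. The composition of the three injections has a fixed point, which gives a triangle.

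A $k$-approximation therefore suffices to test each lift. Each lift has $O(d|X|/t)=O(d^2)$ edges, so the total time is $\tilde O(d^{4+2\delta}/t)$. For sufficiently small $\delta>0$ this is $n^{2-\Omega(1)}$. ∎

## 6. Dynamic graphs

### Proof of Theorem 5

We use the following consequence of the OMv conjecture [HKNS]. Even after polynomial-time preprocessing of an $n\times n$ Boolean matrix $W$, no algorithm answers $n$ online Boolean queries $u^{\mathsf T}Wv$ in total time $O(n^{3-\varepsilon})$.

Take $\ell=8$, $R=\lfloor8k\rfloor$, $n\le N=O(n)$ and $Z=[N]^2$, padding the input with zeros. Call $(b,c)$ real if $W[b,c]=1$. During preprocessing, build $H$ and fix a value $y\in Y$ that occurs in at most $N^2/t$ exceptional points. Such a value exists by averaging. Initialize the dynamic graph with all vertices of $H$ and with those even lines of $H$ whose item is real.

On a query $(u,v)$, first check the exceptional points with this $y$ directly. Then insert the following lines of $H$ with this $y$:

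* lines of types 1 and 5 in rows $b$ with $u_b=1$;
* lines of types 3 and 7 in columns $c$ with $v_c=1$.

There are at most $4N^2/t$ insertions. As in Section 3, a non-exceptional solution gives an 8-cycle, and any cycle of length at most $R$ gives a solution. One approximate girth query thus completes the answer. We then delete the inserted lines.

For distance queries, omit the type-1 lines and query their endpoints instead, as in Section 3.

The graph has size at most $m=O(N^6/t)$. With $\delta=1/(60k)$, we have $m^\delta=O(t^{1-\delta})$. The $n$ rounds take total time
$$O\big(n\cdot(N^2/t)\cdot m^\delta\big)=O(n^3/t^\delta),$$
up to a logarithmic factor for error reduction. This contradicts the OMv conjecture. ∎
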